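\documentclass[12pt]{article}

\usepackage[colorlinks=true, linkcolor=blue, citecolor=blue, urlcolor=blue]{hyperref}
\usepackage{amssymb,amsmath,times}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{proof}{\noindent {\bf Proof:}}{$\Box$ \vspace{2 ex}}

\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\F{{\mathbb F}}
\def\PP{{\mathbb P}}
\def\Aff{{\mathbb A}}
\def\EE{{\mathbb E}}
\def\OO{{\mathcal O}}
\def\Nm{{\rm N}}
\def\hgt{{\rm ht}}
\def\g{{\mathfrak g}}
\def\p{{\mathfrak p}}
\def\ev{{\bf 0}}
\def\od{{\bf 1}}
\newcommand{\D}{\mathrm{d}}

\title{What is the probability that a random cubic surface has a rational point in every nonsingular residue class?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

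\begin{abstract}
We show that for $100\%$ of everywhere locally soluble cubic surfaces over a number field, ordered by height, the closure of the rational points in the adelic points is cut out by at most $16$ parity conditions. These occur only at very large primes whose squares divide the discriminant. Thus weak approximation, as conjectured by Colliot-Th\'el\`ene and Sansuc, holds for almost all cubic surfaces away from at most $16$ primes. It would hold at all primes given the conjectural squarefree sieve for the discriminant.

As an unconditional consequence, we determine the probability that a random integral quaternary cubic form has a nontrivial integral zero in every nonsingular solution class to every modulus. It is approximately $99.9927\%$.
\end{abstract}

\section{Introduction}

A quaternary cubic form
\[
F(x_0,x_1,x_2,x_3)=\sum_{0\le i\le j\le l\le 3}c_{ijl}\,x_ix_jx_l
\]
defines a cubic surface $X_F\subset\PP^3$. Suppose that the $c_{ijl}$ lie in $\Z$. A solution $a\in\Z^4$ of $F(a)\equiv0\pmod N$ is {\it nonsingular} if no prime factor of $N$ divides the vector $\nabla F(a)$. We say that $F$ has the {\it lifting property} if, for every $N\ge1$, every nonsingular solution modulo $N$ is congruent to a nonzero integral zero of $F$. How likely is a random $F$ to have this property?

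A smooth quadric with a rational point is a rational variety. So for nondegenerate quadratic forms in three or more variables the lifting property is the same as isotropy, whose probability was found by Bhargava, Cremona, Fisher, Jones and Keating~\cite{BCFJK}. A general cubic surface is not rational over $\Q$, and one rational point says much less about the others. In this paper we show that the probability of the lifting property for cubic forms is nevertheless
\begin{equation}\label{answer}
\prod_p\rho(p)\approx 99.9927\%,
\end{equation}
where $\rho(p)$ is the probability that a quaternary cubic form over $\Z_p$ has a nontrivial zero. Beneish and Keyes~\cite{BK} computed $\rho(p)$ as a rational function of $p$ and evaluated the product.

We deduce (\ref{answer}) from a theorem on weak approximation. Let $k$ be a number field of degree $d$ with ring of integers $\OO$, and let $k_\infty=k\otimes\R$. Write $V$ for the $20$-dimensional space of quaternary cubic forms, $\Delta$ for the discriminant, which has degree $32$, and $\|\cdot\|$ for the Euclidean norm on $V(k_\infty)$. A statement holds for {\it almost all $F$ of norm at most $A$} if it fails for only $o(A^{20d})$ forms $F\in V(\OO)$ with $\|F\|\le A$, as $A\to\infty$. The surface $X$ satisfies {\it weak approximation} if $X(k)$ is dense in the space $\prod_vX(k_v)$ of adelic points.

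Both the Hasse principle and weak approximation can fail for cubic surfaces~\cite{SD1}. Indeed, Bright, Browning and Loughran~\cite{BBL} showed that weak approximation fails for $100\%$ of the everywhere locally soluble diagonal ones. As they point out, the conjecture of Colliot-Th\'el\`ene and Sansuc~\cite{CTS} on the Brauer--Manin obstruction predicts the opposite for the family of all cubic surfaces: almost all should satisfy weak approximation. The weaker statement that almost all Fano hypersurfaces over $\Q$ satisfy the Hasse principle was conjectured by Poonen and Voloch~\cite{PV}. It was proved by Browning, Le Boudec and Sawin~\cite{BLS} except for cubic surfaces, and very recently for cubic surfaces by Browning and Zanoli~\cite{BZ}.

Our first step extends the theorem of Browning and Zanoli to number fields, and allows finitely many conditions on the point. Call a subset of $\PP^3(k_v)$ {\it basic} if it is compact and open (for $v$ finite), or open and semialgebraic (for $v$ infinite).

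\begin{theorem}\label{count}
Fix $r\ge1$, a finite set $S$ of places of $k$, and basic sets $U_v\subset\PP^3(k_v)$ for $v\in S$. Put $U_v=\PP^3(k_v)$ for $v\notin S$. Then the following holds for almost all $F$ of norm at most $A$. If $X_F(k_v)$ meets $U_v$ for every $v$, then $X_F$ has $r$ rational points lying in every $U_v$, no two of which are congruent modulo a prime of norm greater than $A^d$.
\end{theorem}

The proof follows the second moment method of \cite{BLS}, restricted to ``good'' points as in \cite{BZ}. It sees only points whose height is a small power of $A$. So it cannot reach all moduli for any one surface, and for that we turn to chords and tangents.

Call a line {\it transversal} to a cubic surface $X$ if it meets $X$ in exactly three distinct geometric points $P,Q,R$; we then write $R=P\circ Q$. Let $X$ be smooth over a completion $K$ of $k$. An equivalence relation $\sim$ on $X(K)$ is {\it admissible} if its classes are open and
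\begin{equation}\label{adm}
Q\sim Q'\ \Longrightarrow\ P\circ Q\sim P\circ Q'
\end{equation}
whenever $PQ$ and $PQ'$ are transversal. Two points of $X(K)$ are {\it equivalent} if they are related by every admissible relation. This is a version of Manin's universal equivalence~\cite{Ma}.

\begin{theorem}\label{closure}
Let $X$ be a smooth cubic surface over $k$ and let $P\in X(k)$. If $R_v\in X(k_v)$ is equivalent to $P$ for every place $v$, then $(R_v)$ lies in the closure of $X(k)$.
\end{theorem}

This is a variant of a theorem of Swinnerton-Dyer~\cite{SD2}, who described the closure of $X(k)$ as a union of products of local pieces, with only one piece at places of good reduction. We give a short proof of the form that we need.

To use Theorem~\ref{closure} in a family, we must control the classes uniformly, including at the places of bad reduction. If $v$ is finite and $P\in X_F(k_v)$ is represented by a primitive vector $x\in\OO_v^4$, we define the {\it depth} of $P$ to be $\min_i v(\partial F/\partial x_i\,(x))$. The points of depth $0$ are those with nonsingular reduction. We call a cubic surface {\it mild} if it is smooth, or if its only geometric singularity is one ordinary node.

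\begin{theorem}\label{local}
Let $K=k_v$.
\begin{itemize}
\item[\rm (a)] Let $g\in V(K)$ define a smooth surface and let $R_0\in X_g(K)$. Then $R_0$ has a neighbourhood $U$ in $\PP^3(K)$ such that, for every $f$ close enough to $g$, all points of $X_f(K)\cap U$ are equivalent.
\item[\rm (b)] Suppose that $v$ is finite, with residue characteristic greater than a certain absolute constant $p_0$. Let $F\in V(\OO_v)$ define a smooth surface with mild reduction. Then any two points of $X_F(K)$ whose depths have the same parity are equivalent.
\end{itemize}
\end{theorem}

These three results combine, as indicated in Table~\ref{places}, to give our main theorem.

\begin{theorem}\label{main}
The following holds for almost all $F$ of norm at most $A$. The set
\[
E=\{v\mbox{ finite}:\ \Nm v>A^d,\ v(\Delta(F))\ge2\}
\]
has at most $16$ elements. If $X_F$ is everywhere locally soluble, then there is a subgroup $H\subset(\Z/2\Z)^E$ such that the closure of $X_F(k)$ is
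\[
\Bigl\{(P_v)\in\prod_vX_F(k_v):\ ({\rm depth}\,P_v\bmod2)_{v\in E}\in H\Bigr\}.
\]
In particular, $X_F(k)$ is dense in $\prod_{v\notin E}X_F(k_v)$, and its closure contains every adelic point that has nonsingular reduction at the places of $E$.
\end{theorem}

\begin{table}[ht]
\renewcommand{\arraystretch}{1.2}
\centering
\begin{tabular}{|l||l|l|}\hline
place $v$ & number of classes & classes reached\\\hline\hline
infinite, or of bounded norm & finite & all\\\hline
of large norm, $v(\Delta)\le1$ & one & all\\\hline
in $E$ & at most two & at least that of even depth\\\hline
\end{tabular}
\caption{Local classes on a typical cubic surface.}\label{places}
\end{table}

Following \cite{BCFJK}, let $D$ be a {\it nice distribution} on $V(\R)$, that is, a piecewise smooth and rapidly decaying probability density. The probability of a property of integral forms is then the limit, as $A\to\infty$, of its frequency when $F$ is given the weight $D(F/A)$.

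\begin{corollary}\label{cor}
For every nice distribution, the probability that a random integral quaternary cubic form has the lifting property is given by $(\ref{answer})$.
\end{corollary}

Theorem~\ref{main} is an arithmetic analogue, for almost all surfaces, of work of Hassett and Tschinkel~\cite{HT} over function fields of complex curves. They proved approximation at smooth points of mildly singular fibres, and deduced weak approximation when the discriminant is squarefree.

The paper is organized as follows. Section~\ref{sec:count} proves Theorem~\ref{count}. Gaussian weights reduce the second moment to a local limit theorem for two values of $F$. Section~\ref{sec:closure} proves Theorem~\ref{closure}, by parametrizing a whole local class over a tower of quadratic extensions and then descending the tower. Section~\ref{sec:local} proves Theorem~\ref{local}, using point counts over finite fields and an induction on the depth. Section~\ref{sec:end} deduces Theorem~\ref{main} and Corollary~\ref{cor}.

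Finally, we say what we do not prove. We fall short of weak approximation for almost all cubic surfaces, since we do not show that $H=(\Z/2\Z)^E$. The usual conjecture on square factors of polynomial values predicts that $E$ is empty for almost all $F$, and this would close the gap. That conjecture is open for $\Delta$. Remark~\ref{sharp} shows that the two classes in Theorem~\ref{local}(b) can be distinct, so the gap cannot be closed by improving the local analysis.

\section{Approximation to fixed precision: Proof of Theorem~\ref{count}}\label{sec:count}

\subsection{Preliminaries on good vectors}

We may assume that $S$ contains the infinite places. Implied constants may depend on $k$. For $z\in k_\infty^m$ and $v\mid\infty$, let $|z|_v$ be the Euclidean or Hermitian length of the $v$-component of $z$, and let $d_v=[k_v:\R]$. Put
\[
\|z\|^2=\sum_{v\mid\infty}|z|_v^2,\qquad \Nm(z)=\prod_{v\mid\infty}|z|_v^{d_v},\qquad \gamma(z)=e^{-\pi\|z\|^2}.
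\]
Thus $\int\gamma=1$. Let $\kappa$ be the covolume of $\OO$ in $k_\infty$.

Throughout this section $F\in V(\OO)$ is random, with probability proportional to $\gamma(F/A)$. Each form of norm at most $A$ has probability $\gg A^{-20d}$. So it is enough to show that the assertion of Theorem~\ref{count} fails with probability $o(1)$. Set
\[
B=A^{9/8},\qquad Y=AB^3,\qquad J=(B^4/Y)^d=A^{d/8}.
\]

The height of a subspace $W\subset k^4$ with basis $w_1,\dots,w_e$ is $\hgt(W)=\Nm(w_1\wedge\dots\wedge w_e)/\Nm\g$, where $\g$ is the ideal generated by the Pl\"ucker coordinates. We use three facts from Schmidt~\cite{Sch}: the lattice $W\cap\OO^4$ has covolume $\asymp\hgt(W)$; a subspace and its annihilator have the same height; and $O(h^4)$ subspaces have height at most $h$. We also use the standard fact that a lattice of rank $m$ with $m$ independent vectors of length $O(B)$ has $O(B^m/\mbox{covolume})$ vectors of length $O(B)$.

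Call $x\in\OO^4$ {\it good} if
\begin{itemize}
\item[(i)] its coordinates generate $\OO$, and $B<|x|_v<2B$ for all $v\mid\infty$; and
\item[(ii)] it is a zero of three $k$-linearly independent linear forms $\ell$ over $\OO$ with $\|\ell\|\le B^{2/5}$.
\end{itemize}

\begin{lemma}\label{good}
Only $o(B^{4d})$ vectors satisfy {\rm (i)} but not {\rm (ii)}.
\end{lemma}

\begin{proof}
The linear forms over $\OO$ vanishing at $x$ make up a lattice of covolume $\asymp B^d$. Let $\mu_1\le\mu_2\le\mu_3$ be its successive minima with respect to independence over $k$. Up to bounded factors, its ordinary successive minima are the $\mu_i$, each taken $d$ times. So $\mu_1\mu_2\mu_3\asymp B$ by Minkowski's theorem.

If (ii) fails, then $\mu_1\ll B^{3/10}$. Thus $x$ lies in a hyperplane $W$ of height $O(B^{3d/10})$ that is spanned by integral vectors of length $O(B^{3/10})$. Each such $W$ contains $O(B^{3d}/\hgt(W))$ vectors $x$. Summing over dyadic ranges of $\hgt(W)$ gives $O(B^{3d+9d/10})$.
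\end{proof}

For linearly independent good vectors $x,y$, put $u=x/B$ and $w=y/B$, and let $\g$ be the ideal generated by the coordinates of $x\wedge y$. Define
\[
\Theta(x,y)=\frac{\Nm\g}{\Nm(u\wedge w)}=\frac{B^{2d}}{\hgt(kx+ky)}.
\]

\begin{lemma}\label{tail}
For $T\ge1$, the sum of $\Theta(x,y)$ over the pairs with $\Theta(x,y)>T$ is $O(B^{8d}/T)$.
\end{lemma}

\begin{proof}
There are $O(h^4)$ planes of height between $h$ and $2h$, and each is spanned by $O(B^{4d}/h^2)$ pairs. Together they contribute $O(B^{6d}h)$. Now sum over dyadic $h\le B^{2d}/T$.
\end{proof}

\subsection{A local limit theorem}

Let $g_{x,y}$ be the density on $k_\infty^2$ of $(f(u),f(w))$, where $f\in V(k_\infty)$ has density $\gamma$. It is a centred Gaussian. If $\nu(u)$ denotes the vector of cubic monomials in $u$, then
\begin{equation}\label{gmax}
g_{x,y}\le g_{x,y}(0,0)=\Nm(\nu(u)\wedge\nu(w))^{-1}\ll\Nm(u\wedge w)^{-1}.
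\end{equation}
For the last step, note that $\nu(u)$ and $u^{\otimes3}$ differ by a fixed injective linear map, and that at each infinite place
\[
|u^{\otimes3}\wedge w^{\otimes3}|^2=|u|^6|w|^6-|\langle u,w\rangle|^6\ge|u|^4|w|^4|u\wedge w|^2 .
\]

\begin{lemma}\label{llt}
Let $x,y$ be linearly independent good vectors. The image $I$ of the map $V(\OO)\to\OO^2$, $F\mapsto(F(x),F(y))$, has index $\Nm\g$ and contains $\g\times\g$. Uniformly in $x$, $y$ and $(a,b)\in I$,
\[
\Pr\bigl(F(x)=a,\ F(y)=b\bigr)=(1+o(1))\,\kappa^2\,\Nm\g\;Y^{-2d}\,g_{x,y}(a/Y,b/Y).
\]
Also $\Pr(F(x)=a)\ll Y^{-d}$ for all $a\in\OO$.
\end{lemma}

\begin{proof}
The first assertion can be checked over each $\OO_v$. There we choose a basis in which $x=(1,0,0,0)$ and $y=(\lambda,\mu,0,0)$, where $\mu$ generates $\g$ and is coprime to $\lambda$. Then $I$ is given by the congruence $b\equiv\lambda^3a\pmod\mu$.

Let $\Lambda$ be the kernel of the map and let $Z$ be its real span. As in \cite[Lemma~2.1]{BZ}, consider the products of a form from (ii) for $x$, a form from (ii) for $y$, and a coordinate function. These span the space of cubic forms vanishing at $x$ and $y$, as one sees by taking $x$ and $y$ to be basis vectors of $k^4$. They have norm $O(B^{4/5})=O(A^{9/10})$. Hence $A^{-1}\Lambda$ has a fundamental domain of diameter $O(A^{-1/10})$.

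The forms with given values $(a,b)$ make up a coset of $\Lambda$, and have a common orthogonal projection $F^\perp$ to $Z^\perp$. Comparing a Riemann sum with its integral, we see that the sum of $\gamma(F/A)$ over this coset is
\[
(1+o(1))\,\gamma(F^\perp/A)\,A^{18d}/{\rm covol}(\Lambda).
\]
The sum over all of $V(\OO)$ is $(1+o(1))A^{20d}\kappa^{-20}$. So the probability is asymptotic to the product of two factors: the Gaussian density $A^{-2d}\gamma(F^\perp/A)$ on $Z^\perp$, and the covolume $\kappa^{20}/{\rm covol}(\Lambda)$ of the projection of $V(\OO)$. This product is unchanged when we identify $Z^\perp$ with $k_\infty^2$ by evaluating at $x$ and $y$. The two factors then become $Y^{-2d}g_{x,y}(a/Y,b/Y)$ and $\kappa^2\Nm\g$.

The last assertion follows in the same way, using products of the forms in (ii) with quadratic monomials.
\end{proof}

\subsection{The variance}

Fix $n\ge1$ and $0<\varepsilon<1$, and put $M=n!$. For $a\in\OO$ define
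\[
\delta(a)=\begin{cases}\kappa\,(M/\varepsilon Y)^d\,\gamma(a/\varepsilon Y)&\mbox{if }a\in M\OO,\\0&\mbox{otherwise,}\end{cases}
\qquad h(a)={\bf 1}_{a=0}-\delta(a).
\]
As $A\to\infty$ we have
\begin{equation}\label{hsums}
\sum_ah(a)=o(1),\qquad\sum_a|h(a)|\le2+o(1),\qquad\sum_a|h(a)|\,\|a\|\ll\varepsilon Y.
\end{equation}
Let $\mathcal X$ be the set of good $x$ with $[x]\in U_v$ for all $v$, and put
\[
\mathcal N(F)=\#\{x\in\mathcal X:F(x)=0\},\qquad\mathcal L(F)=\sum_{x\in\mathcal X}\delta(F(x)).
\]

\begin{lemma}\label{variance}
If $T\ge1$ and $n\ge4^dT$, then
\[
\limsup_{A\to\infty}\ J^{-2}\,\EE(\mathcal N-\mathcal L)^2\le C/T+C_T\,\varepsilon,
\]
where $C$ depends only on $k$, and $C_T$ only on $k$ and $T$.
\end{lemma}

\begin{proof}
We must sum $e(x,y)=\EE\bigl(h(F(x))h(F(y))\bigr)$ over $x,y\in\mathcal X$.

Suppose first that $x$ and $y$ are dependent. Then $y$ is $x$ times a unit of bounded size, so there are $O(B^{4d})$ such pairs. By the Cauchy--Schwarz inequality, (\ref{hsums}) and the last part of Lemma~\ref{llt}, each has $e(x,y)\ll Y^{-d}$. They contribute $O(J)=o(J^2)$.

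For independent pairs, Lemma~\ref{llt}, (\ref{gmax}) and (\ref{hsums}) give $e(x,y)\ll\Theta(x,y)Y^{-2d}$. By Lemma~\ref{tail}, those with $\Theta>T$ contribute $O(J^2/T)$.

Suppose finally that $\Theta\le T$. Since $|u\wedge w|_v\le4$ for all $v\mid\infty$, we have $\Nm\g\le4^dT$, and each $|u\wedge w|_v$ is bounded below in terms of $T$. The first bound shows that $M\in\g$, so that $h(a)h(b)$ is supported in $I$. The second shows that $g_{x,y}$ and its gradient are $O_T(1)$. Hence
\[
Y^{2d}e(x,y)=\kappa^2\Nm\g\sum_{a,b}h(a)h(b)\Bigl(g_{x,y}(0,0)+O_T\Bigl(\frac{\|a\|+\|b\|}Y\Bigr)\Bigr)+o(1),
\]
which is $O_T(\varepsilon)+o(1)$ by (\ref{hsums}). There are $O(B^{8d})$ pairs, and the lemma follows.
\end{proof}

\subsection{The local densities}

Give $\mathcal V=V(k_\infty)\times\prod_{v\nmid\infty}V(\OO_v)$ the product of the measure with density $\gamma$ and the Haar probability measures. As $A\to\infty$, the random point $\widetilde F=(F/A,(F)_v)$ converges in distribution to this measure.

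For $v\mid\infty$ let $\Omega_v=\{u\in k_v^4:1<|u|_v<2,\ [u]\in U_v\}$. For finite $v$ let $\Omega_v$ be the set of primitive $u\in\OO_v^4$ with $[u]\in U_v$, and let $\mu_v$ be the Haar probability measure on $\OO_v^4$. For $f=(f_v)\in\mathcal V$, define $\sigma_{n,\varepsilon}(f)=\kappa^{-3}\prod_v\sigma_v$, where
\[
\sigma_v=\begin{cases}\displaystyle\varepsilon^{-d_v}\int_{\Omega_v}e^{-\pi|f_v(u)|^2/\varepsilon^2}\,\D u&\mbox{if }v\mid\infty,\\[.12in]
\#(\OO_v/M\OO_v)\cdot\mu_v\{u\in\Omega_v:f_v(u)\in M\OO_v\}&\mbox{if }v\nmid\infty.\end{cases}
\]
This is a continuous function of $f$, since $\sigma_v=1-\Nm v^{-4}$ whenever $v\notin S$ and $v\nmid M$.

By Lemma~\ref{good}, dropping condition (ii) changes $\mathcal L(F)$ by $o(J)$. Vectors with coprime coordinates are equidistributed in regions and in residue classes, by M\"obius inversion. Therefore, for fixed $n$ and $\varepsilon$,
\begin{equation}\label{Lasymp}
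\mathcal L(F)/J=\sigma_{n,\varepsilon}(\widetilde F)+o(1),
\end{equation}
uniformly for $F/A$ in any bounded set.

Let $\mathcal E\subset\mathcal V$ be the set of $f$ such that, for every $v$, the surface $X_{f_v}$ is smooth and has a $k_v$-point in $U_v$.

\begin{lemma}\label{positive}
For almost every $f\in\mathcal E$, we have $\inf_{n,\varepsilon}\sigma_{n,\varepsilon}(f)>0$.
\end{lemma}

\begin{proof}
Near a smooth zero in $\Omega_v$, the function $f_v$ is one of a system of local coordinates. So each single factor $\sigma_v$ is bounded below, independently of $n$ and $\varepsilon$. We may therefore ignore any finite set of places, depending on $f$.

For $v\notin S$ with residue field $\F_q$, put
\[
\tau_v=q^{-3}\,\#\{u\in\F_q^4:f_v(u)=0,\ \nabla f_v(u)\ne0\}.
\]
By Hensel's lemma, $\sigma_v\ge\tau_v$ when $v\mid M$. The event that $(1:0:0:0)$ is a smooth zero modulo $v$ has probability $q^{-1}(1-q^{-3})$, and depends only on the coefficients of the monomials divisible by $x_0^2$. No cubic monomial is divisible by both $x_0^2$ and $x_1^2$. So the corresponding events for the points of $\PP^3(\F_q)$ are pairwise independent. It follows that $\tau_v$ has mean $1+O(q^{-3})$ and variance $O(q^{-2})$.

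Order the finite places by residue characteristic, so that those dividing $n!$ form an initial segment. The $\tau_v$ are independent and $\sum_v\Nm v^{-2}<\infty$. Hence $\sum(\tau_v-1)^2$ converges almost surely, and so does $\sum(\tau_v-1)$, by Kolmogorov's theorem. After finitely many places are omitted, the series $\sum\log\tau_v$ therefore converges, and the partial products of the $\tau_v$ are bounded below.
\end{proof}

\subsection{Conclusion}

Define $\mathcal E_n$ in the same way as $\mathcal E$, but using only the places that lie in $S$ or divide $n!$. These sets decrease to $\mathcal E$. They have null boundary, because the condition at an infinite place is semialgebraic, and the condition at a finite place is open and closed in $\{\Delta\ne0\}$.

Let $\eta>0$. By Lemma~\ref{positive} there is $c>0$ such that $\{f\in\mathcal E:\inf\sigma_{n,\varepsilon}(f)\le2c\}$ has measure less than $\eta$. Choose $T$ with $C/T<\eta c^2$. Next choose $n\ge4^dT$ such that $\mathcal E_n\setminus\mathcal E$ has measure less than $\eta$. Finally choose $\varepsilon$ with $C_T\varepsilon<\eta c^2$.

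The closure of $\{f\in\mathcal E_n:\sigma_{n,\varepsilon}(f)\le2c\}$ has measure less than $2\eta$, so it contains $\widetilde F$ with probability at most $2\eta+o(1)$. By Lemma~\ref{variance}, we have $|\mathcal N-\mathcal L|>cJ$ with probability at most $2\eta+o(1)$. Singular forms have probability $o(1)$. So by (\ref{Lasymp}), outside an event of probability $4\eta+o(1)$, every $F$ satisfying the hypothesis of Theorem~\ref{count} has $\mathcal N(F)\ge cJ/2$. Each rational point is counted $O(1)$ times and $J\to\infty$, so we obtain $r$ points.

If two distinct points $[x]$ and $[y]$ are congruent modulo a prime of norm greater than $A^d$, then $\Theta(x,y)>(A/4)^d$. By (\ref{gmax}) and Lemmas~\ref{tail} and~\ref{llt}, the expected number of such pairs of good zeros is $O(J^2/A^d)=o(1)$. Since $\eta$ was arbitrary, Theorem~\ref{count} is proved.

\section{The closure of the rational points: Proof of Theorem~\ref{closure}}\label{sec:closure}

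\subsection{Preliminaries on chords and tangents}\label{prelim}

Let $X$ be a mild cubic surface over a field of characteristic not $2$ or $3$. It is geometrically integral and contains finitely many lines. If $P=(1:0:0:0)$ is a smooth point, then $X$ has an equation $x_0^2F_1+x_0F_2+F_3=0$, where $F_i$ is a form of degree $i$ in $x_1,x_2,x_3$. The line $PQ$ is transversal exactly when $Q\in X$ lies off the curve
\begin{equation}\label{badcurve}
F_1\,(F_2^2-4F_1F_3)=0,
\end{equation}
and $Q\mapsto P\circ Q$ is an involution of the complement of this curve.

Call a smooth point $P$ {\it ordinary} if it lies on no geometric line of $X$. The tangent plane at an ordinary point $P$ meets $X$ in a geometrically integral cubic $C_P$ whose only singular point is $P$. Projection from $P$ identifies $C_P\setminus\{P\}$ with an open subset of the line of tangent directions at $P$. For ordinary $P_0$, set
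\[
Z(P_0)=\{(P_1,P_2):\ P_1\in C_{P_0}\setminus\{P_0\}\mbox{ is ordinary},\ P_2\in C_{P_1}\setminus\{P_1\}\},
\]
and let $\varphi(P_1,P_2)=P_2$. Then $Z(P_0)$ is a nonempty open subset of a projectivized vector bundle over an open subset of $\PP^1$. So it is a smooth surface, rational over the field of definition of $P_0$. The curves $C_{P_1}$ are irreducible and distinct, so $\varphi$ is a dominant map to the smooth locus $X^{\rm sm}$.

Now let $X$ be smooth over $K=k_v$. We shall often use that the $K$-points of a proper closed subvariety of $X$, or of $\Aff^N$, are nowhere dense.

\begin{lemma}\label{law}
An admissible relation on $X(K)$ has finitely many classes. They carry a commutative operation $\circ$, satisfying $a\circ(a\circ b)=b$, such that $[R]=[P]\circ[Q]$ whenever $P,Q,R\in X(K)$ are the intersection points, with multiplicity, of a $K$-line not contained in $X$.
\end{lemma}

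\begin{proof}
Finiteness follows from compactness. Suppose that $P\sim P'$ and $Q\sim Q'$, with $PQ$ and $P'Q'$ transversal. Choose $Q''\sim Q$ with $PQ''$ and $P'Q''$ transversal. Then
\[
P\circ Q\sim P\circ Q''\sim P'\circ Q''\sim P'\circ Q'
\]
by (\ref{adm}). This defines the operation, and gives its properties for transversal lines. Any other line as in the statement is a limit of transversal lines $PQ_n$ with $Q_n\to Q$; when $Q=P$, we let $Q_n$ approach $P$ in the given tangent direction. Then $P\circ Q_n\to R$, and we conclude because classes are open.
\end{proof}

In particular, all points of $C_{P}(K)\setminus\{P\}$ have class $[P]\circ[P]$. Applying this twice, we see that for an ordinary point $P_0\in X(K)$,
\begin{equation}\label{oneclass}
\mbox{all points of }\varphi\bigl(Z(P_0)(K)\bigr)\mbox{ lie in one class.}
\end{equation}

\subsection{Parametrizing a class over a tower of quadratic extensions}

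Let $X$ be a smooth cubic surface over $k$ with a rational point $P$, and fix $K=k_v$. Let $k'$ be the union of the subfields of $K$ that are reached from $k$ by finite towers of quadratic extensions. It is a field.

The set $X(k')$ is dense in $X(K)$. Indeed, let $R\in X(K)$ with $PR$ transversal. A $k$-line through $P$ that is close to $PR$ meets $X$ in two further $K$-points, one of them close to $R$. These two points are given by a quadratic equation over $k$.

We say that a rational map $\Psi:\Aff^N\dashrightarrow X$ {\it covers} a nonempty open set $U\subset X(K)$ if $U$ lies in the closure of the set of values of $\Psi$ on $K^N$. Such a map is dominant, and it still covers $U$ when restricted to a dense Zariski open set. A {\it patch} is a nonempty open set that is covered by a map defined over $k'$.

\begin{lemma}\label{patches}
Lying in a common patch is an admissible relation on $X(K)$, and each of its classes is a patch.
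\end{lemma}

\begin{proof}
We make four observations.

(i) {\it A patch exists.} Take an ordinary point $P_0\in X(k')$, and a $K$-point of $Z(P_0)$ at which $\varphi$ is \'etale. Then $\varphi$ covers a neighbourhood of the image of this point.

(ii) {\it If $U$ is a patch and $Q\in X(k')$, then $Q\circ U=\{Q\circ R:R\in U,\ QR\mbox{ transversal}\}$ is a patch.} If $\Psi$ covers $U$, then $s\mapsto Q\circ\Psi(s)$ covers $Q\circ U$.

(iii) {\it Every $R\in X(K)$ lies in a patch.} Take a patch $U$ and a point $R_1\in U$ with $RR_1$ transversal. If $Q\in X(k')$ is close to $R\circ R_1$, then $R\in Q\circ U$.

(iv) {\it If two patches $U_1,U_2$ meet, then their union is a patch.} Let $\Psi_i$ cover $U_i$, and put
\[
\Psi(s_1,s_2,s_3)=\Psi_2(s_3)\circ\bigl(\Psi_2(s_2)\circ\Psi_1(s_1)\bigr).
\]
The closure of its set of values contains $R_3\circ(R_2\circ R_1)$ for all $(R_1,R_2,R_3)\in U_1\times U_2\times U_2$ for which both lines are transversal. Given $R_1\in U_1$, a general choice of $R_2=R_3$ gives the value $R_1$. Given $R_2\in U_2$, a general choice of $R_1=R_3$ in $U_1\cap U_2$ gives the value $R_2$.

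By (iii) and (iv) we have an equivalence relation with open classes. Each class is also closed, hence compact. So it is a finite union of patches through one of its points, and is a patch by (iv). To check (\ref{adm}), let $R,R'$ lie in a patch $U$, and let $Q\in X(K)$ with $QR$ and $QR'$ transversal. If $Q_1\in X(k')$ is close to $Q$, then $Q\circ R$ and $Q\circ R'$ both lie in the patch $Q_1\circ U$.
\end{proof}

For the rest of this section, ``class'' refers to the relation of Lemma~\ref{patches}. We descend the tower by the classical device of joining a point to its quadratic conjugate, which has been used in approximation problems before (see, e.g., \cite{TZ}).

\begin{lemma}\label{descent}
Some class is covered by a rational map defined over $k$.
\end{lemma}

\begin{proof}
Every class is covered by a map defined over a finite tower. So it is enough to descend one step, from $L(\sqrt\alpha)\subset K$ to $L$. Let $\Psi'$ be defined over $L(\sqrt\alpha)$ and cover the class $a$, and let $\Psi''$ be its Galois conjugate. The map
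\[
\Psi(s,t)=\Psi'(s+\sqrt\alpha\,t)\circ\Psi''(s-\sqrt\alpha\,t)
\]
is Galois invariant, and so is defined over $L$. Over $K$ the two arguments $s\pm\sqrt\alpha\,t$ vary independently. Fix the second, so that $\Psi''$ takes a fixed value $Q$. If $R$ has class $a\circ[Q]$ and $QR$ is transversal, then $Q\circ R$ has class $a$, and so is a limit of values of $\Psi'$. Hence $\Psi$ covers $a\circ[Q]$.
\end{proof}

\subsection{Conclusion}

Let $T$ be a finite set of places with $v\notin T$, and let $R\in X(k_v)$ lie in the class of $P$. We claim that there are rational points arbitrarily close to $R$ at $v$, and to $P$ at the places of $T$.

Let $\Psi$ be defined over $k$ and cover a class $a$, and consider
\[
\Phi(s,s')=\Psi(s')\circ\bigl(\Psi(s)\circ P\bigr).
\]
At a general point of the diagonal $s=s'$, the map $\Phi$ is regular with value $P$. We use such a point at each place of $T$.

At $v$, choose $s$ so that $\Psi(s)\in a$ and the line joining $\Psi(s)$ to $P$ is transversal. Put $Q=\Psi(s)\circ P$. After moving $R$ slightly, we may suppose that $QR$ is transversal. Then $Q\circ R$ has class $(a\circ[P])\circ[P]=a$. So we can choose $s'$ with $\Psi(s')$ close to $Q\circ R$, and then $\Phi(s,s')$ is close to $R$. Weak approximation on $\Aff^{2N}$ now proves the claim.

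In the situation of Theorem~\ref{closure}, each $R_v$ lies in the class of $P$, by Lemma~\ref{patches}. Given finitely many places, we apply the claim to each in turn, taking $T$ to consist of the others. Classes are open, so we can keep the rational point in the same classes at these places throughout. This proves Theorem~\ref{closure}.

\section{The classes over a local field: Proof of Theorem~\ref{local}}\label{sec:local}

In this section, ``class'' refers to an arbitrary admissible relation on the surface in question.

\subsection{Uniformity}

Let $g$ and $R_0$ be as in part (a). Choose an ordinary point $P_0\in X_g(K)$. Then choose $z\in Z(P_0)(K)$ such that $\varphi$ is \'etale at $z$ and the line joining $\varphi(z)$ to $R_0$ is transversal. Put $Q_0=\varphi(z)\circ R_0$.

For $f$ near $g$, the implicit function theorem gives points $P_0(f),Q_0(f)\in X_f(K)$ that vary analytically with $f$ and equal $P_0,Q_0$ at $f=g$. If $R\in X_f(K)$ and $(f,R)$ is near $(g,R_0)$, then $Q_0(f)\circ R$ is near $\varphi(z)$. By the inverse function theorem with parameters, it is therefore the image of a $K$-point of $Z(P_0(f))$. By (\ref{oneclass}), its class does not depend on $R$. Hence neither does the class of $R$, and part (a) follows.

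\subsection{Some counting over finite fields}

Let $X$ be a mild cubic surface, $P_0$ an ordinary point, and $R$ a smooth point. Define $W(P_0,R)$ to be the scheme of pairs $(z,z')\in Z(P_0)^2$ such that $\varphi$ is \'etale at $z$ and $z'$, the line joining $R$ to $\varphi(z)$ is transversal, and
\[
\varphi(z')=R\circ\varphi(z).
\]
It is a fibre product of two \'etale schemes over an open subset of $X^{\rm sm}$. So it is itself \'etale over $X^{\rm sm}$. The idea of composing parametrizations so as to obtain irreducible fibres goes back to \cite{SD2}.

\begin{lemma}\label{irred}
Over an algebraically closed field of characteristic $0$, the scheme $W(P_0,R)$ is nonempty and irreducible for all $R$ in a dense open subset of $X$.
\end{lemma}

\begin{proof}
We first note that $X^{\rm sm}$ is simply connected. If $X$ is smooth, this holds because $X$ is rational. Otherwise $X$ is given by $x_0F_2+F_3=0$, where the smooth conic $F_2=0$ meets the cubic $F_3=0$ in six distinct points. The open set $F_2\ne0$ of $X$ is isomorphic to the complement of this conic in $\PP^2$. Its only nontrivial connected \'etale cover is obtained by adjoining a square root of $F_2/x_1^2$. That cover ramifies along the six lines through the node, since $F_2$ vanishes simply on each.

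Let $\mathcal F$ and $\mathcal F'$ be the Galois closures of the extensions of the function field of $X$ given by $z\mapsto\varphi(z)$ and $z\mapsto R\circ\varphi(z)$. Let $\Gamma\subset X$ be a curve outside which $\mathcal F$ is unramified. On each component of $\Gamma$ choose a point $Q_i\in X^{\rm sm}$.

The maps $R\mapsto Q_i\circ R$ are birational. So for $R$ in a dense open set, each line $RQ_i$ is transversal and $R\circ Q_i\notin\Gamma$. Then $\mathcal F'$ is unramified at each $Q_i$, and so $\mathcal F\cap\mathcal F'$ is unramified along every curve of $X$. By purity of the branch locus it defines an \'etale cover of $X^{\rm sm}$, which must be trivial. Thus $\mathcal F$ and $\mathcal F'$ are linearly disjoint, and the generic fibre of the \'etale map $W(P_0,R)\to X$ is the spectrum of a field.
\end{proof}

\begin{lemma}\label{ff}
There is an absolute constant $p_0$ with the following property. Every mild cubic surface $X$ over a finite field $\F_q$ of characteristic greater than $p_0$ has an ordinary $\F_q$-point $P_0$ such that $W(P_0,R)(\F_q)\ne\emptyset$ for all but $O(q)$ points $R\in X^{\rm sm}(\F_q)$. The implied constant is absolute.
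\end{lemma}

\begin{proof}
Our constructions give schemes of finite type over $\Z[1/6]$. By \cite[9.7.7]{EGA}, the triples $(F,P_0,R)$ for which $W(P_0,R)$ is defined, nonempty and geometrically irreducible form a constructible set $\mathcal G$. By \cite[9.5.3]{EGA}, the mild $F$ whose fibre $\mathcal G_F$ is not dense in $X_F\times X_F$ also form a constructible set. By Lemma~\ref{irred} this set has no point of characteristic $0$. So it lies over finitely many primes.

Away from these primes, the complement of $\mathcal G_F$ has dimension at most $3$, and so has $O(q^3)$ points over $\F_q$. By the Lang--Weil estimate~\cite{LW}, which is uniform in families, $X$ has $q^2+O(q^{3/2})$ points, and so does $W(P_0,R)$ whenever $(P_0,R)\in\mathcal G_F$. The lemma follows on averaging over $P_0$.
\end{proof}

\subsection{Points of depth zero}

Now let $F$ and $K$ be as in part (b), and write $X=X_F$. Let $\pi$ be a uniformizer, let $\F_q$ be the residue field, and denote reduction by a bar. We enlarge $p_0$ as necessary.

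Lift the point given by Lemma~\ref{ff} to $P_0\in X(K)$. Let $\mathcal B\subset\overline X(\F_q)$ consist of the $O(q)$ exceptional points, together with the node if there is one. Suppose that $R\in X(K)$ and $\overline R\notin\mathcal B$. The definition of $W(P_0,R)$ makes sense over $\OO_v$. It gives a scheme that is \'etale over the smooth locus of the model $F=0$, and whose special fibre is $W(\overline P_0,\overline R)$. By Hensel's lemma this scheme has an $\OO_v$-point. So $R=\varphi(z)\circ\varphi(z')$ for some $z,z'\in Z(P_0)(K)$. By (\ref{oneclass}), all such $R$ lie in one class, which we call $\ev$.

Let $R$ be any point of depth $0$. By (\ref{badcurve}), for all but $O(q)$ points $\overline Q\in\overline X(\F_q)$ the line $\overline R\,\overline Q$ is transversal and neither $\overline Q$ nor $\overline R\circ\overline Q$ lies in $\mathcal B$. Lifting one such point, we find that $[R]=\ev\circ\ev$. In particular $\ev\circ\ev=\ev$, and every point of depth $0$ has class $\ev$.

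\subsection{Points of positive depth}

It remains to treat points that reduce to a node. Move the node to $(1:0:0:0)$ and put $f(z)=F(1,z_1,z_2,z_3)$. The Hessian of $f$ is invertible at the node, so by Hensel's lemma $f$ has a critical point in $\pi\OO_v^3$. After a translation we have
\[
f(z)=t+f_2(z)+f_3(z),
\]
where $0\ne t\in\pi\OO_v$ and $f_i$ is a form of degree $i$. The conic $\overline f_2=0$ is smooth, and $\overline f_3$ vanishes at six of its geometric points. The points of depth $j\ge1$ are the zeros $z=\pi^je$ of $f$ with $e\in\OO_v^3$ primitive. They can exist only if $\pi^2\mid t$, as we now assume. For such a point and a primitive $u\in\OO_v^3$, write
\begin{equation}\label{expand}
f(z+su)=s\,\bigl(L(u)+s\,G(u)+s^2f_3(u)\bigr).
\end{equation}
Here $L$ is $\pi^j$ times a primitive linear form, and $G\equiv f_2\pmod\pi$.

\medskip\noindent{\it Depth one.} Let $\Sigma$ be the affine quadric $\overline f_2(e)=-\overline{t/\pi^2}$. It has at least $q^2-q$ nonzero $\F_q$-points. These are smooth, so by Hensel's lemma they are exactly the vectors $\overline e$ arising from points $\pi e$ of depth $1$.

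Suppose that $P=\pi e$ and $P''=\pi e''$ have depth $1$ and that $\overline f_2(\overline e''-\overline e)\ne0$. With $u=e''-e$, the polynomial (\ref{expand}) reduces to $s^2(\overline f_2(u)+s\overline f_3(u))$. So the third point of the line $PP''$ has depth $0$, and $[P]\circ[P'']=\ev$.

For fixed $\overline e$, the condition $\overline f_2(\overline e''-\overline e)=0$ defines a plane section of $\Sigma$, which has at most $2q$ points. So any two points $P,P'$ of depth $1$ have a common partner $P''$, and then $[P]=\ev\circ[P'']=[P']$. Thus all points of depth $1$ lie in one class $\od$, possibly equal to $\ev$, and
\begin{equation}\label{z2}
\od\circ\od=\ev,\qquad\od\circ\ev=\od.
\end{equation}

\noindent{\it Depth $j\ge2$.} The conic $\overline f_2=0$ has $q+1$ points. At most eight of them are zeros of $\overline f_3$ or of the reduction of $L/\pi^j$. Choose a nonzero vector $\overline u$ representing some other point. The equation
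\[
L(u)/\pi+G(u)+\pi f_3(u)=0
\]
reduces to $\overline f_2(u)=0$, so by Hensel's lemma it has a solution $u$ lifting $\overline u$. The roots of (\ref{expand}) are then $0$, $\pi$ and $L(u)/(\pi f_3(u))$, and the last has valuation $j-1$. So our point lies on a line whose other two points have depths $1$ and $j-1$. By induction and (\ref{z2}), its class is $\ev$ if $j$ is even and $\od$ if $j$ is odd. This proves Theorem~\ref{local}.

\begin{remark}\label{sharp}\rm
The parity condition cannot be removed. Suppose that $v(t)=2$, that $\Sigma$ contains no $\F_q$-line, and that $\overline f_2$ and $\overline f_3$ have no common zero in $\PP^2(\F_q)$. Then the depths that occur are $0$ and $1$. Consider a line with primitive direction $u$ through a point of depth $1$. If $\overline f_2(u)\ne0$, exactly two of its three points reduce to the node. If $\overline f_2(u)=0$, then $v(L(u))=1$ and $f_3(u)$ is a unit, so the quadratic factor in (\ref{expand}) is irreducible by Eisenstein's criterion. Hence the depths of three collinear $K$-points have even sum, and the partition by depth is admissible.
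\end{remark}

\section{All places at once: Proof of Theorem~\ref{main}}\label{sec:end}

\subsection{Sieving the large primes}

\begin{lemma}\label{square}
If $F\in V(\OO_v)$ and $X_F(k_v)$ has a point of positive depth, then $v(\Delta(F))\ge2$.
\end{lemma}

\begin{proof}
Move the point to $(1:0:0:0)$. Then $F=G+x_0^2\ell$, where $G=x_0F_2+F_3$ is singular at the point and $\ell(x_1,x_2,x_3)\equiv0\pmod\pi$. It suffices to show that $\Delta(G+x_0^2\ell)$ has no terms of degree less than $2$ in the coefficients of $\ell$. This is a polynomial identity, so we may check it over $\C$ with $F_2$ nondegenerate. There $x_0^2\ell$ is the sum of a form singular at the point and a form $x_0\sum_{i\ge1}\lambda_i\,\partial G/\partial x_i$, which is tangent to the ${\rm GL}_4$-orbit of $G$. The discriminant vanishes at $G$, and so do its derivatives in both these directions.
\end{proof}

\begin{lemma}\label{sieve}
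Let $\eta>0$. If $N_0$ is large enough, then all but $(\eta+o(1))A^{20d}$ forms $F$ of norm at most $A$ have the following two properties. The reduction of $X_F$ is mild whenever $\Nm v>N_0$, and $v(\Delta(F))\le1$ whenever $N_0<\Nm v\le A^d$.
\end{lemma}

\begin{proof}
The discriminant is irreducible, and a general singular cubic surface has just one node. So there is a closed subscheme $\mathcal Y\subset V$ over $\Z$, with generic fibre of codimension at least $2$, that contains the forms which are not mild and those with $\Delta=\nabla\Delta=0$. Ekedahl's sieve (\cite{Ek}; see \cite[\S3]{BBL} for number fields) says that the forms reducing into $\mathcal Y$ modulo some prime of norm greater than $N_0$ have upper density tending to $0$ as $N_0\to\infty$. We discard these forms.

Suppose that $F$ remains, and that $\p^2\mid\Delta(F)$ with $\Nm\p>N_0$. Then the derivative of $\Delta$ with respect to some coefficient is nonzero modulo $\p$. Once the other $19$ coefficients are fixed, this one lies in at most $32$ classes modulo $\p^2$. So the number of $F$ for which this happens with $\Nm\p\le A^d$ is
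\[
\ll A^{19d}\sum_{N_0<\Nm\p\le A^d}\Bigl(\frac{A^d}{\Nm\p^2}+1\Bigr)\ll A^{20d}\Bigl(\frac1{N_0}+\frac1{\log A}\Bigr).
\]
\end{proof}

\subsection{Conclusion}

We may assume that $\Delta(F)\ne0$. Then $A^{2d\,\#E}\le|\Nm\Delta(F)|\ll A^{32d}$, so $\#E\le16$ for large $A$.

Fix $\eta>0$, take $N_0\ge p_0^d$ as in Lemma~\ref{sieve}, and discard the exceptions to that lemma. Let $S$ consist of the infinite places and the places of norm at most $N_0$. By Lemma~\ref{square} and Theorem~\ref{local}(b), at each place $v\notin S\cup E$ all points have depth $0$ and are equivalent.

For $v\in S$ let $\mathcal K_v$ be the compact set of $f\in V(k_v)$ that have norm at most $1$ and satisfy $|\Delta(f)|_v\ge\beta$. We choose $\beta>0$ so small that, after discarding another $(\eta+o(1))A^{20d}$ forms, we have $F/A\in\mathcal K_v$ for infinite $v$ and $F\in\mathcal K_v$ for finite $v\in S$.

The set of pairs $(f,R)$ with $f\in\mathcal K_v$ and $R\in X_f(k_v)$ is compact. So by Theorem~\ref{local}(a) we can cover $\PP^3(k_v)$ by finitely many balls $U$, each so small that for every $f\in\mathcal K_v$ all points of $X_f(k_v)\cap U$ are equivalent. There are finitely many ways to choose one ball for each $v\in S$. We apply Theorem~\ref{count} with $r=17$ to each choice, and discard the $o(A^{20d})$ exceptions.

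Let $F$ be a remaining form with $X_F$ everywhere locally soluble. Let $(P_v)$ be an adelic point of even depth at each place of $E$. We obtain $17$ rational points equivalent to $P_v$ at every $v\in S$. For each $v\in E$, at most one of them reduces to the node. So one of them has depth $0$ at all places of $E$. By Theorem~\ref{local}(b), this point is equivalent to $P_v$ at every place. By Theorem~\ref{closure}, $(P_v)$ lies in the closure of $X_F(k)$.

It remains to describe the whole closure. Equivalence has open classes by Theorem~\ref{local}(a), so it is itself admissible. Let $\mathcal M_v$ be its set of classes on $X_F(k_v)$. The product $\mathcal M=\prod_v\mathcal M_v$ is finite. By Theorem~\ref{closure}, the closure of $X_F(k)$ is the preimage of the image $\mathcal I$ of $X_F(k)$ in $\mathcal M$. The same theorem shows that the rational points over any element of $\mathcal I$ are Zariski dense. Hence $\mathcal I$ is closed under $\circ$.

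Let $E'\subset E$ be the set of places with two classes. By (\ref{z2}) we have $\mathcal M=\mathcal M'\times(\Z/2\Z)^{E'}$, where $\circ$ is addition on the second factor. We have shown that $\mathcal I\supset\mathcal M'\times\{0\}$. Therefore $\mathcal I=\mathcal M'\times H'$ for a subgroup $H'$, and we take $H=H'\times(\Z/2\Z)^{E\setminus E'}$. Since $\eta$ was arbitrary, Theorem~\ref{main} follows.

\medskip
To prove Corollary~\ref{cor}, take $k=\Q$. Let $F$ be everywhere locally soluble and satisfy the conclusion of Theorem~\ref{main}. Given a nonsingular solution $a$ modulo $N$, Hensel's lemma lifts it to a $p$-adic zero of depth $0$ for each $p\mid N$. At the other primes of $E$ we choose any points of depth $0$; these exist because, by Lemma~\ref{sieve}, we may assume that the reduction there is mild. Theorem~\ref{main} then gives a primitive integral zero congruent modulo $N$ to a unit multiple of $a$. A suitable nonzero multiple of this zero is congruent to $a$. Conversely, the lifting property with $N=1$ implies local solubility.

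So the lifting property agrees with everywhere local solubility for almost all $F$ of norm at most $A$. By rapid decay, the two properties have the same probability under any nice distribution. A real cubic form always has a nontrivial zero, so the probability of everywhere local solubility is $\prod_p\rho(p)$. This is \cite[Theorem~3.6]{PV} for the uniform distribution, and it extends to nice distributions by approximation with boxes, as in \cite[\S2]{BCFJK}. This proves Corollary~\ref{cor}.

\end{document}
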